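\documentclass[letterpaper]{article}

\usepackage[letterpaper,margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Hoh}{\mathrm{H}}
\newcommand{\Hred}{\widetilde{\mathrm{H}}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ascr}{\mathscr{A}}
\newcommand{\Dscr}{\mathscr{D}}
\newcommand{\Oscr}{\mathscr{O}}
\newcommand{\Pscr}{\mathscr{P}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
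\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title{The kernel of the Loday assembly map for integral group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
    \noindent
    This paper shows that the Loday assembly map $\Hoh_*(BG;\K(\ZZ))\rightarrow\K_*(\ZZ[G])$
    fails to be injective for every non-trivial finite group $G$. For each prime $p$ dividing
    the order of $G$, the kernel contains elements of arbitrarily large $p$-power order. The
    map also fails to be injective for every residually finite group with torsion. The proof
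    compares the growth of torsion in the source and in the target when $G$ has order $p$.

    \paragraph{Mathematics Subject Classification 2020}
    Primary: 19D50, 19B28. Secondary: 19F27, 55N20, 55P42.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{An example}\label{sec:example}

Let $C_3$ be a cyclic group of order $3$ with generator $g$. As a unit of the group ring, $g$
has a class $[g]\in\K_1(\ZZ[C_3])$. Multiplying by this class is the simplest way to produce
elements in the higher $K$-groups of $\ZZ[C_3]$ from the $K$-groups of $\ZZ$. Take a generator
$x$ of $\K_{13}(\ZZ)\cong\ZZ$. Is the product $x\cdot[g]\in\K_{14}(\ZZ[C_3])$ non-zero?

The topology of the classifying space gives no reason for it to vanish. The product is the
image of a class $x\otimes[g]$ in the generalized homology group $\Hoh_{14}(BC_3;\K(\ZZ))$,
and this class has order $3$. It is, however, divisible by $9$. The three groups
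\begin{equation*}
    \Hoh_1(C_3;\K_{13}(\ZZ)),\qquad\Hoh_5(C_3;\K_9(\ZZ)),\qquad\Hoh_9(C_3;\K_5(\ZZ))
\end{equation*}
each have order $3$, they survive the Atiyah-Hirzebruch spectral sequence, and they fit
together into a cyclic group of order $27$ with $x\otimes[g]$ at the bottom.

There is no room for this cyclic group in the $K$-theory of the group ring. Its image dies in
$\K_{14}(\ZZ[\frac13][C_3])$, and every $3$-primary class with that property comes from the
group $1+X\FF_3[X]/(X^8)$ of big Witt vectors of length $7$, which has exponent $9$.
Therefore $x\cdot[g]=0$.

These assertions are proved below, and I return to the example in Section~\ref{sec:products}.
The same comparison works at every prime. The cyclic groups coming from the classifying space
grow exponentially with the degree, while the exponent of the Witt vectors grows only linearly.

\subsection{Overview}\label{sec:overview}

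For a group $G$ and a ring $A$, Loday~\cite{loday} defined the assembly map
\begin{equation*}
    \alpha_{G,A}:\Hoh_*(BG;\K(A))\rightarrow\K_*(A[G]).
\end{equation*}
The case $A=\ZZ$ is the one that arises in geometric topology, and I write $\alpha_G$ for
$\alpha_{G,\ZZ}$. In degrees $0$ and $1$ this map is the split inclusion of $\ZZ$ and of
$\{\pm1\}\times G^{\mathrm{ab}}$. Its cokernels are the reduced projective class group and the
Whitehead group.

Most of what is known in higher degrees points toward injectivity. The Farrell-Jones conjecture
predicts that $\alpha_G$ is bijective when $G$ is torsion-free; see the survey of L\"uck and
Reich~\cite{luck-reich}. Carlsson and Pedersen~\cite{carlsson-pedersen} proved split injectivity
for a large class of torsion-free groups. B\"okstedt, Hsiang, and Madsen~\cite{bhm} proved that
$\alpha_G$ is rationally injective whenever the homology groups of $G$ are finitely generated,
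whether or not $G$ has torsion. There are also integral injectivity theorems for groups with
torsion, such as that of Bartels and Rosenthal~\cite{bartels-rosenthal}. They concern the assembly
map for the family of finite subgroups, which is the identity when $G$ is finite. So, they do
not address the following problem.

\begin{problem}\label{prob:injective}
    Is $\alpha_G$ injective for every group $G$? Is it injective when $G$ is finite?
\end{problem}

The closest earlier result that I know is due to Ullmann and Wu~\cite{ullmann-wu}, who showed
that $\alpha_{G,A}$ can have a kernel when $G$ is finite and $A$ is a finite field. Over a finite
field in which $|G|$ is invertible, $\K_2(A[G])$ vanishes, so that even the ordinary homology
group $\Hoh_2(G;\ZZ)$ is lost. This cannot happen over $\ZZ$, where the Dennis trace shows that
a class in the kernel of $\alpha_G$ has zero image in $\Hoh_*(G;\ZZ)$. A counterexample to
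Problem~\ref{prob:injective} must therefore involve the higher $K$-groups of $\ZZ$. To my
knowledge, none was known.

\subsection{The kernel of assembly}\label{sec:main}

The answer to Problem~\ref{prob:injective} is negative for every finite group except the
trivial one.

\begin{theorem}\label{thm:main}
    Let $G$ be a finite group, and let $p$ be a prime dividing $|G|$. Let $m$ be a positive
    integer, divisible by $2p-2$ if $p$ is odd and congruent to $4$ modulo $8$ if $p=2$. Then,
    the kernel of
    \begin{equation*}
        \alpha_G:\Hoh_m(BG;\K(\ZZ))\rightarrow\K_m(\ZZ[G])
    \end{equation*}
    contains an element whose order is a power of $p$ and is at least
    \begin{equation*}
        \frac{p^{\frac{m}{2p-2}-1}}{m\,|G|}.
    \end{equation*}
    In particular, $\alpha_G$ is not injective.
\end{theorem}

For a cyclic group of odd prime order $p$, there is a kernel in every even degree $m\geq 6p-4$.
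For the group of order $2$, there is a kernel in degree $12$. When $p$ is irregular, there is
also a kernel in an odd degree below $2p-3$; for instance, there is one in degree $23$ when
$p=691$. The theorem extends to residually finite groups with torsion and to coefficients in
any ring of integers. One consequence is that a subgroup of $\GL_r(\ZZ)$ has injective assembly
map if and only if it is torsion-free.

Each of the two estimates in the proof has a history. The upper bound comes from a localization
sequence relating $\K(\ZZ[C_p])$ to the $K$-theory of the ring spectrum
$\tau_{\geq0}\ZZ^{tC_p}$. This sequence is a form of the one that Land and
Tamme~\cite{land-tamme,land-tamme-pushouts} attach to Rim's pullback square for $\ZZ[C_p]$, and
I understand that Krause and Nikolaus have also used it. The ring spectrum is $\THH(\FF_p)$ by
Nikolaus and Scholze~\cite{nikolaus-scholze}, and its $K$-groups were computed by
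Bay{\i}nd{\i}r and Moulinos~\cite{bayindir-moulinos}. The lower bound reflects the presence in
$\K(\ZZ)$ of a shifted piece of connective complex $K$-theory, which is known from the work of
Dwyer and Mitchell~\cite{dwyer-mitchell}. I derive both bounds in the form needed here. The
new point is that they are incompatible with the injectivity of assembly.

Section~\ref{sec:target} contains the upper bound, and Section~\ref{sec:source} contains the
lower bound. They are compared in Section~\ref{sec:kernel}, where Theorem~\ref{thm:main} is
proved. Infinite groups and irregular primes are treated in Section~\ref{sec:examples}.

\section{The $K$-theory of $\ZZ[C_p]$}\label{sec:target}

\subsection{Conventions}

For spectra $E$ and $X$, write $E_m(X)=\pi_m(E\wedge X)$. For a group $G$, set
\begin{equation*}
    \Hoh_m(BG;E)=E_m(\Sigma^\infty BG_+)=\pi_mE\oplus\Hred_m(BG;E).
\end{equation*}
The Moore spectrum $\Sph/p$ has cells in dimensions $0$ and $1$. I write $E/p=E\wedge\Sph/p$ and
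$\K_t(A;\ZZ/p)=\pi_t(\K(A)/p)$.

The assembly map is induced by the composite
\begin{equation*}
    \Sigma^\infty BG_+\wedge\K(A)\rightarrow\K(\ZZ[G])\wedge\K(A)\rightarrow\K(A[G]),
\end{equation*}
where the first map comes from $G\subseteq\GL_1(\ZZ[G])$. It is natural in $G$ and in $A$. An
element $g\in G$ defines a loop in $BG$, and smashing this loop with $x\in\K_t(\ZZ)$ gives a
class $x\otimes[g]\in\Hred_{t+1}(BG;\K(\ZZ))$. Up to sign, its image under $\alpha_G$ is the
product $x\cdot[g]$.

From now on, $C=C_p$ is cyclic of prime order $p$ with generator $g$. The groups
$\Hred_m(BC;E)$ are $p$-primary torsion groups, and they do not change when $E$ is replaced by
its $p$-completion. Let $\zeta$ be a primitive $p$th root of unity, and put
\begin{equation*}
    \Oscr=\ZZ[1/p],\qquad\Oscr'=\ZZ[1/p,\zeta].
\end{equation*}
Sending $g$ to $(1,\zeta)$ identifies $\Oscr[C]$ with $\Oscr\times\Oscr'$.

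\subsection{Permutation modules}

Let $\Pscr$ be the category of $\ZZ[C]$-modules that are finite direct sums of copies of $\ZZ$
and $\ZZ[C]$, and let $\Lambda=\End_{\ZZ[C]}(\ZZ\oplus\ZZ[C])$. Right $\Lambda$-modules are the
same as contravariant additive functors from $\Pscr$ to abelian groups. The functor $h_M$
represented by $M\in\Pscr$ is projective. I will use the exact sequence
\begin{equation}\label{eq:periodic}
    0\rightarrow\ZZ\xrightarrow{N}\ZZ[C]\xrightarrow{g-1}\ZZ[C]\rightarrow\ZZ\rightarrow0,
\end{equation}
where $N=1+g+\cdots+g^{p-1}$. The first statement of the next lemma is well known; see
Tambara~\cite{tambara}.

\begin{lemma}\label{lem:regular}
    The ring $\Lambda$ has finite global dimension. For $m\geq1$, the kernel of
    $\K_m(\Lambda)\rightarrow\K_m(\Lambda[1/p])$ is finite of order prime to $p$.
    \begin{proof}
        Since $\Lambda$ is finite over $\ZZ$, its global dimension is the supremum of the
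        projective dimensions of its simple modules. Each simple module is killed by a prime.
        After inverting $p$, the module $\ZZ$ becomes a summand of $\ZZ[C]$, so $\Lambda[1/p]$ is
        Morita equivalent to the hereditary ring $\Oscr[C]$. Hence, the simple modules killed by
        primes other than $p$ have projective dimension at most $1$.

        The ring $\Lambda/p=\End_{\FF_p[C]}(\FF_p\oplus\FF_p[C])$ has two simple modules $S$ and
        $S'$, both with endomorphism ring $\FF_p$. Their values on the pair $(\ZZ,\ZZ[C])$ are
        $(\FF_p,0)$ and $(0,\FF_p)$. The $C$-invariants of~\eqref{eq:periodic} form the complex
        \begin{equation*}
            \ZZ\xrightarrow{1}\ZZ\xrightarrow{0}\ZZ\xrightarrow{p}\ZZ.
        \end{equation*}
        Thus,~\eqref{eq:periodic} gives a projective resolution
        \begin{equation*}
            0\rightarrow h_{\ZZ}\rightarrow h_{\ZZ[C]}\rightarrow h_{\ZZ[C]}\rightarrow
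            h_{\ZZ}\rightarrow S\rightarrow0.
        \end{equation*}
        The module $h_\ZZ/p$ has projective dimension $1$, and it has length $2$ with composition
        factors $S$ and $S'$. So, $S'$ has finite projective dimension too. This proves the
        first statement.

        Quillen's resolution, localization, and d\'evissage theorems~\cite{quillen} now give an
        exact sequence
        \begin{equation*}
            \K_m(\FF_p)\oplus\K_m(\FF_p)\rightarrow\K_m(\Lambda)\rightarrow\K_m(\Lambda[1/p]),
        \end{equation*}
        and $\K_m(\FF_p)$ is finite of order prime to $p$ for $m\geq1$.
    \end{proof}
\end{lemma}

\subsection{The quotient by the free modules}

Let $\Ascr$ be the stable $\infty$-category of bounded complexes in $\Pscr$, with the chain
homotopy equivalences inverted. Its idempotent completion is $\Perf(\Lambda)$. The stable
subcategory $\langle\ZZ[C]\rangle$ generated by $\ZZ[C]$ has idempotent completion
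$\Perf(\ZZ[C])$. The Verdier quotient $\Ascr/\langle\ZZ[C]\rangle$ is generated by the image of
$\ZZ$. Let $R$ be the endomorphism ring spectrum of this image. The localization theorem for
stable $\infty$-categories~\cite{bgt} gives exact sequences
\begin{equation}\label{eq:localization}
    \K_{m+1}(R)\rightarrow\K_m(\ZZ[C])\rightarrow\K_m(\Lambda).
\end{equation}

That such a ring $R$ is a truncation of a stable endomorphism ring is a familiar principle; see
Booth~\cite{booth}. Here is the argument in the case at hand.

\begin{lemma}\label{lem:quotient}
    As an associative ring spectrum, $R$ is equivalent to $\THH(\FF_p)$.
    \begin{proof}
        Let $\Dscr=\Fun(BC,\Perf(\ZZ))$. This is a symmetric monoidal stable $\infty$-category
        with unit $\ZZ$, in which $\langle\ZZ[C]\rangle$ is a tensor ideal. So, the endomorphism
        ring $T$ of $\ZZ$ in $\Dscr/\langle\ZZ[C]\rangle$ is an $E_\infty$-ring. The evident exact
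        functor $\Ascr\rightarrow\Dscr$ induces a map of associative ring spectra $R\rightarrow T$.

        Let $P\rightarrow\ZZ$ be the periodic free resolution obtained by
        splicing~\eqref{eq:periodic}, and let $P_{\leq j}$ be the subcomplex in degrees at most $j$.
        In both $\Ascr$ and $\Dscr$, the map
        \begin{equation*}
            \colim_j\map(X,P_{\leq j})\rightarrow\map(X,\ZZ)
        \end{equation*}
        is an equivalence for $X=\ZZ[C]$, and hence for every $X$ in $\langle\ZZ[C]\rangle$.
        Therefore, in either ind-category, the cofiber of $\colim_jP_{\leq j}\rightarrow\ZZ$ is the
        localization of $\ZZ$ away from $\langle\ZZ[C]\rangle$. Maps into this cofiber compute maps
        in the quotient~\cite[Theorem I.3.3]{nikolaus-scholze}. Since invariants and homotopy
        invariants agree on $P_{\leq j}$, one finds
        \begin{equation*}
            R\simeq\cofib(P^C\rightarrow\ZZ),\qquad T\simeq\cofib(P^C\rightarrow\ZZ^{hC}).
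        \end{equation*}
        The first formula shows that $\pi_tR$ is $\FF_p$ for even $t\geq0$ and is zero otherwise.
        The cofiber of $R\rightarrow T$ is the cofiber of $\ZZ\rightarrow\ZZ^{hC}$, which has
        homotopy only in negative degrees. Thus, $R\simeq\tau_{\geq0}T$, and $R$ is an
        $E_\infty$-ring.

        The sequence~\eqref{eq:periodic} gives an equivalence $\ZZ\simeq\Sigma^2\ZZ$ in
        $\Dscr/\langle\ZZ[C]\rangle$, that is, a unit $u\in\pi_2T$. Hence, $\pi_*R=\FF_p[u]$. By
        the Hopkins-Mahowald theorem~\cite[Theorem 4.18]{mnn}, an $E_2$-ring in which $p=0$ receives
        an $E_2$-map from $\FF_p$. This makes $R$ an associative $\FF_p$-algebra. The class $u$
        defines a map to $R$ from the free associative $\FF_p$-algebra on a generator of degree
        $2$, and this map is an isomorphism on homotopy groups. B\"okstedt's theorem says that the
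        $\FF_p$-algebra $\THH(\FF_p)$ also has polynomial homotopy on a class of degree $2$, so it
        is equivalent to the same free algebra.
    \end{proof}
\end{lemma}

\subsection{The upper bound}

Let $\WW_n(\FF_p)$ be the group of big Witt vectors of length $n$. It is isomorphic to the
multiplicative group $1+X\FF_p[X]/(X^{n+1})$, so it is killed by any power of $p$ that exceeds
$n$. The least such power is $p^{e(n)}$, where
\begin{equation*}
    e(n)=\lfloor\log_pn\rfloor+1.
\end{equation*}

\begin{theorem}[Bay{\i}nd{\i}r-Moulinos~\cite{bayindir-moulinos}]\label{thm:bm}
    For every prime $p$ and every $n\geq1$,
    \begin{equation*}
        \K_{2n}(\THH(\FF_p))=0,\qquad\K_{2n+1}(\THH(\FF_p))\cong\K_{2n+1}(\FF_p)\oplus\WW_n(\FF_p).
    \end{equation*}
\end{theorem}

\begin{proposition}\label{prop:upper}
    Let $m\geq1$, and let $z\in\K_m(\ZZ[C])$ be an element of $p$-power order whose image in
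    $\K_m(\Oscr[C])$ is zero. If $m$ is odd, then $z=0$. If $m=2n$, then $p^{e(n)}z=0$.
    \begin{proof}
        The composite $\K(\ZZ[C])\rightarrow\K(\Lambda)\rightarrow\K(\Lambda[1/p])\simeq\K(\Oscr[C])$
        is extension of scalars. By Lemma~\ref{lem:regular}, $z$ maps to zero in $\K_m(\Lambda)$.
        Localize~\eqref{eq:localization} at $p$, which does not affect the $p$-primary torsion. Then,
        $z$ lifts to $\K_{m+1}(R)_{(p)}$. By Lemma~\ref{lem:quotient} and Theorem~\ref{thm:bm},
        this group is zero if $m$ is odd and is $\WW_n(\FF_p)$ if $m=2n$.
    \end{proof}
\end{proposition}

\section{The $\K(\ZZ)$-homology of $BC_p$}\label{sec:source}

Until Section~\ref{sec:two}, the prime $p$ is odd, and $q=2p-2$. The group
$\Delta=(\ZZ/p)^\times$ acts on $C$ by $g\mapsto g^d$ and on $\Oscr'$ by $\zeta\mapsto\zeta^d$.
Let $\omega:\Delta\rightarrow\ZZ_p^\times$ be the Teichm\"uller character. Every
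$\ZZ_p[\Delta]$-module is the direct sum of its $\omega^i$-eigenspaces for $1\leq i\leq p-1$.

\subsection{\'Etale descent}

The arithmetic input at odd primes is the Quillen-Lichtenbaum conjecture, which follows from
the theorem of Rost and Voevodsky~\cite{voevodsky}. For the form stated here,
see~\cite[Section VI.8]{weibel} and Thomason's descent theorem~\cite{thomason}.

\begin{theorem}\label{thm:ql}
    Let $A$ be $\Oscr$ or $\Oscr'$.
    \begin{enumerate}[(a)]
        \item For $j\geq2$, there are natural isomorphisms
            \begin{equation*}
                \K_{2j-1}(A)\otimes\ZZ_p\cong\Hoh^1(A,\ZZ_p(j)),\qquad
                \K_{2j-2}(A)\otimes\ZZ_p\cong\Hoh^2(A,\ZZ_p(j))
            \end{equation*}
            of finitely generated $\ZZ_p$-modules, where the cohomology is \'etale cohomology.
        \item For $j\geq2$, there is an isomorphism $\K_{2j-1}(A;\ZZ/p)\cong\Hoh^1(A,\ZZ/p(j))$ and
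            an exact sequence
            \begin{equation*}
                0\rightarrow\Hoh^2(A,\ZZ/p(j+1))\rightarrow\K_{2j}(A;\ZZ/p)\rightarrow
                \Hoh^0(A,\ZZ/p(j))\rightarrow0.
            \end{equation*}
        \item The map $\K(A)/p\rightarrow L_{K(1)}\K(A)/p$ is an isomorphism on $\pi_t$ for $t\geq2$.
    \end{enumerate}
\end{theorem}

Since $\K_t(\FF_p;\ZZ/p)=0$ for $t\neq0$, localization shows that
$\K_t(\ZZ;\ZZ/p)\cong\K_t(\Oscr;\ZZ/p)$ for $t\geq2$. Also, $\Oscr^\times=\{\pm1\}\times p^\ZZ$,
$\Pic(\Oscr)=0$, and $\Br(\Oscr)=\ZZ/2$. So, the Kummer sequence gives
\begin{equation}\label{eq:kummer}
    \Hoh^1(\Oscr,\mu_p)\cong\ZZ/p,\qquad\Hoh^2(\Oscr,\mu_p)=0.
\end{equation}
Call a map $\Sigma^q\Sph/p\rightarrow\Sph/p$ an Adams map if it induces an isomorphism on complex
$K$-theory. Such maps exist by~\cite{adams}.

\begin{lemma}\label{lem:modp}
    \begin{enumerate}[(a)]
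        \item Every Adams map induces isomorphisms $\K_t(\ZZ;\ZZ/p)\rightarrow\K_{t+q}(\ZZ;\ZZ/p)$
            for $t\geq2$.
        \item If $t\equiv2\pmod q$, then $\K_t(\ZZ;\ZZ/p)=0$.
        \item If $t\equiv1\pmod q$, then $\K_t(\ZZ;\ZZ/p)$ has order $p$ for $t>1$ and is zero for
            $t\leq1$.
        \item If $t\equiv0\pmod q$, then the map $\K(\ZZ)\rightarrow\ku$ given by $\ZZ\subseteq\CC$
            induces an injection $\K_t(\ZZ;\ZZ/p)\rightarrow\pi_t(\ku/p)$.
    \end{enumerate}
    \begin{proof}
        An Adams map is a $K(1)$-equivalence, and it remains one after smashing with any spectrum.
        So, (a) follows from Theorem~\ref{thm:ql}(c).

        The groups $\K_t(\ZZ;\ZZ/p)$ vanish for $t<0$. They vanish for $t=1$ and $t=2$ as well, since
        $\K_0(\ZZ)=\ZZ$ and $\K_1(\ZZ)\cong\K_2(\ZZ)\cong\ZZ/2$. Now, (b) follows from (a). The sheaf
        $\ZZ/p(j)$ depends only on $j$ modulo $p-1$, so (c) follows from Theorem~\ref{thm:ql}(b)
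        and~\eqref{eq:kummer}.

        The same two facts show that $\K_{rq}(\ZZ;\ZZ/p)$ has order $p$ for $r\geq1$, and this is
        clear for $r=0$. The $r$th iterate of an Adams map, restricted to the bottom cell, is a class
        in $\pi_{rq}(\Sph/p)$ with non-zero image in $\pi_{rq}(\ku/p)$. The unit map of $\ku$ factors
        through $\K(\ZZ)$, and (d) follows.
    \end{proof}
\end{lemma}

\subsection{A filtration by Moore spectra}

The spectrum $\Sigma^\infty BC$ is $p$-complete, and the idempotents of $\ZZ_p[\Delta]$ split
it~\cite{holzsager} as
\begin{equation*}
    \Sigma^\infty BC\simeq B_1\vee\cdots\vee B_{p-1}.
\end{equation*}
For any spectrum $E$, the group $E_m(B_i)$ is the $\omega^i$-eigenspace of $\Hred_m(BC;E)$.
Since $\Delta$ acts on $\Hoh_{2j-1}(C;\ZZ)$ by $\omega^j$, the integral homology of $B_i$ is
$\ZZ/p$ in degrees $2i-1+kq$ for $k\geq0$ and is zero otherwise.

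Fix $i$. A minimal cell structure on $B_i$ gives an exhaustive filtration
\begin{equation*}
    0=B^{(-1)}\rightarrow B^{(0)}\rightarrow B^{(1)}\rightarrow\cdots
\end{equation*}
with quotients
\begin{equation*}
    M_k=B^{(k)}/B^{(k-1)}\simeq\Sigma^{2i-1+kq}\Sph/p.
\end{equation*}
For $k\geq1$, the spectrum $Q_k=B^{(k)}/B^{(k-2)}$ sits in a cofiber sequence
\begin{equation*}
    M_{k-1}\xrightarrow{\iota}Q_k\xrightarrow{\pi}M_k.
\end{equation*}
The following classical fact controls the extensions in the homology of $B_i$.

\begin{lemma}\label{lem:theta}
    There is a suspended Adams map $\theta_k:M_k\rightarrow M_{k-1}$ such that
    $p\cdot\id_{Q_k}=\iota\theta_k\pi$.
    \begin{proof}
        As $p$ is odd, the group of self-maps of $\Sph/p$ is $\ZZ/p$, and these maps are detected by
        integral homology. In particular, $p\iota=0$, so $p\cdot\id_{Q_k}=f\pi$ for some
        $f:M_k\rightarrow Q_k$. Then, $\pi f\pi=p\pi=0$. Since $\pi$ is surjective on integral
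        homology, $\pi f=0$. Thus, $f=\iota\theta_k$ for some $\theta_k$.

        By Atiyah's completion theorem~\cite{atiyah}, $\KU^0(\Sigma^\infty BC)$ is the free
        $\ZZ_p$-module on the classes $\chi-1$, where $\chi$ runs over the non-trivial characters of
        $C$. This is the regular representation of $\Delta$, so $\KU^0(B_i)\cong\ZZ_p$. The integral
        cohomology of $B_i$, and of every subquotient of the filtration, is concentrated in even
        degrees. So, the Atiyah-Hirzebruch spectral sequences for $\KU$-cohomology collapse. It
        follows that $\KU^0(B^{(k)})$ is a finite quotient of $\ZZ_p$ and that $\KU^0(Q_k)$ is a
        subgroup of it of order $p^2$. Hence, $\KU^0(Q_k)$ is cyclic, and multiplication by $p$ on it
        is non-zero. Therefore, $\theta_k$ induces a non-zero map
        $\KU^0(M_{k-1})\rightarrow\KU^0(M_k)$. Both groups have order $p$, and the odd groups
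        vanish, so $\theta_k$ is an isomorphism on $K$-theory.
    \end{proof}
\end{lemma}

\subsection{The lower bound at odd primes}

For $n\geq1$, put
\begin{equation*}
    a(n)=\left\lfloor\frac{n-1}{p-1}\right\rfloor.
\end{equation*}

\begin{proposition}\label{prop:lower}
    The $\omega^n$-eigenspace of $\Hred_{2n}(BC;\K(\ZZ))$ is cyclic of order $p^{a(n)}$.
    \begin{proof}
        Write $E=\K(\ZZ)$, $m=2n$, and $a=a(n)$. Then, $n=i+a(p-1)$ with $1\leq i\leq p-1$, and the
        group in question is $E_m(B_i)$. For every $s$,
        \begin{equation*}
            E_{m+s}(M_k)=\K_{1+s+(a-k)q}(\ZZ;\ZZ/p).
        \end{equation*}
        So, Lemma~\ref{lem:modp} gives the following.
        \begin{enumerate}[(1)]
            \item $E_{m+1}(M_k)=0$ for all $k$.
            \item $E_m(M_k)$ has order $p$ for $0\leq k\leq a-1$ and is zero for $k\geq a$.
            \item $E_{m-1}(M_k)\rightarrow\ku_{m-1}(M_k)$ is injective for all $k$.
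        \end{enumerate}
        In addition, $\ku_m(M_k)=0$, because $\ku/p$ has no odd homotopy.

        First, I claim that $E_{m-1}(B^{(k)})\rightarrow\ku_{m-1}(B^{(k)})$ is injective for all $k$.
        This is trivial for $k=-1$. Suppose that it holds for $k-1$, and let $w$ be in the kernel
        for $k$. By (3), $w$ comes from a class $w'\in E_{m-1}(B^{(k-1)})$. The map
        $\ku_{m-1}(B^{(k-1)})\rightarrow\ku_{m-1}(B^{(k)})$ is injective since $\ku_m(M_k)=0$. So,
        $w'$ maps to zero in $\ku_{m-1}(B^{(k-1)})$, and $w'=0$ by induction. This proves the claim.

        Consider the boundary map $E_m(M_k)\rightarrow E_{m-1}(B^{(k-1)})$. Its composite with the
        injection of the claim factors through $\ku_m(M_k)=0$, so the boundary map is zero. Together
        with (1), this gives short exact sequences
        \begin{equation}\label{eq:symbol}
            0\rightarrow E_m(B^{(k-1)})\rightarrow E_m(B^{(k)})\xrightarrow{\sigma_k}E_m(M_k)\rightarrow0.
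        \end{equation}
        By (2), the group $E_m(B_i)=E_m(B^{(a-1)})$ has order $p^a$.

        It remains to solve the extension problems. Let $1\leq k\leq a-1$ and $y\in E_m(B^{(k)})$.
        Then, $py$ lies in $E_m(B^{(k-1)})$. By Lemma~\ref{lem:theta}, its image in $E_m(Q_k)$ is
        \begin{equation*}
            \iota_*\sigma_{k-1}(py)=\iota_*(\theta_k)_*\sigma_k(y).
        \end{equation*}
        The map $\iota_*$ is injective by (1), so $\sigma_{k-1}(py)=(\theta_k)_*\sigma_k(y)$. Since
        $1+(a-k)q\geq2$, the map $(\theta_k)_*$ is bijective by Lemma~\ref{lem:modp}(a). Thus, if
        $a\geq1$ and $\sigma_{a-1}(y)\neq0$, then $\sigma_0(p^{a-1}y)\neq0$, and $y$ has order $p^a$.
    \end{proof}
\end{proposition}

\subsection{The lower bound at the prime $2$}\label{sec:two}

At the prime $2$, the homotopy type of $\K(\ZZ)$ is known completely. By the work of Rognes and
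Weibel~\cite{rognes-weibel}, it agrees with the model introduced by B\"okstedt~\cite{bokstedt}.
That is, after $2$-completion there is a fiber sequence of spectra
\begin{equation}\label{eq:jk}
    \K(\ZZ)\rightarrow\ko\rightarrow\Sigma^4\ku;
\end{equation}
see also~\cite{rognes}. I will use the standard
computations~\cite{bruner-greenlees,bruner-greenlees-real}
\begin{equation*}
    \Hred_{2j-1}(BC_2;\ku)\cong\ZZ/2^j\quad(j\geq1),\qquad\Hred_{8k+5}(BC_2;\ko)=0.
\end{equation*}

\begin{proposition}\label{prop:two}
    Let $k\geq0$. Then, $\Hred_{8k+4}(BC_2;\K(\ZZ))$ contains an element of order $2^{4k+1}$, and
    $\K_{8k+4}(\ZZ[\frac12])$ has no $2$-torsion.
    \begin{proof}
        Smashing~\eqref{eq:jk} with $\Sigma^\infty BC_2$ gives an exact sequence
        \begin{equation*}
            \Hred_{8k+5}(BC_2;\ko)\rightarrow\Hred_{8k+1}(BC_2;\ku)\rightarrow\Hred_{8k+4}(BC_2;\K(\ZZ)).
        \end{equation*}
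        The first term is zero, and the second is $\ZZ/2^{4k+1}$. This proves the first statement.

        Since $\pi_{8k+5}\Sigma^4\ku=0$, the group $\K_{8k+4}(\ZZ)\otimes\ZZ_2$ injects into
        $\pi_{8k+4}\ko\otimes\ZZ_2\cong\ZZ_2$, so it is torsion-free. The positive $K$-groups of
        $\FF_2$ have odd order, so $\K_{8k+4}(\ZZ)$ and $\K_{8k+4}(\ZZ[\frac12])$ agree at $2$.
    \end{proof}
\end{proposition}

\section{The kernel}\label{sec:kernel}

\subsection{Groups of prime order}

\begin{theorem}\label{thm:cyclic}
    Let $C$ be cyclic of prime order $p$.
    \begin{enumerate}[(a)]
        \item Suppose that $p$ is odd and that $a(n)>e(n)$, which is the case for all $n\geq3p-2$.
            Then, the kernel of $\alpha_C$ contains an element of order $p^{a(n)-e(n)}$ in the
            $\omega^n$-eigenspace of $\Hred_{2n}(BC;\K(\ZZ))$.
        \item Suppose that $p=2$ and that $n=4k+2$ with $k\geq1$. Then, the kernel of $\alpha_C$
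            contains an element of $\Hred_{2n}(BC;\K(\ZZ))$ of order $2^{n-1-e(n)}>1$.
    \end{enumerate}
    \begin{proof}
        For (a), let $y$ generate the cyclic group of Proposition~\ref{prop:lower}. Consider the
        image of $\alpha_C(y)$ in
        \begin{equation*}
            \K_{2n}(\Oscr[C])=\K_{2n}(\Oscr)\oplus\K_{2n}(\Oscr').
        \end{equation*}
        The first component is zero, because $y$ is a reduced class and assembly is natural for
        $C\rightarrow1$. Naturality for automorphisms of $C$ shows that the second component is a
        $p$-primary torsion class in the $\omega^n$-eigenspace of
        \begin{equation*}
            V=\K_{2n}(\Oscr')\otimes\ZZ_p\cong\Hoh^2(\Oscr',\ZZ_p(n+1)).
        \end{equation*}
        The group $V/p$ injects into
        \begin{equation*}
            \Hoh^2(\Oscr',\ZZ/p(n+1))\cong\Hoh^2(\Oscr',\mu_p)\otimes\mu_p^{\otimes n},
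        \end{equation*}
        and $\Delta$ acts on $\mu_p^{\otimes n}$ by $\omega^n$. So, the $\omega^n$-eigenspace of $V/p$
        injects into $\Hoh^2(\Oscr',\mu_p)^\Delta$. The extension $\Oscr\subseteq\Oscr'$ is \'etale
        and Galois with group $\Delta$, of order prime to $p$. Hence, this group of invariants is
        $\Hoh^2(\Oscr,\mu_p)$, which is zero by~\eqref{eq:kummer}. By Nakayama's lemma, the
        $\omega^n$-eigenspace of $V$ is zero.

        Thus, $\alpha_C(y)$ dies in $\K_{2n}(\Oscr[C])$. Proposition~\ref{prop:upper} shows that
        $p^{e(n)}y$ is in the kernel of $\alpha_C$, and this element has order $p^{a(n)-e(n)}$.

        Now, let $n\geq3p-2$. Then, $a(n)\geq3$, so $a(n)>e(n)$ if $e(n)\leq2$. If $e=e(n)\geq3$,
        then $n\geq p^{e-1}$, and
        \begin{equation*}
            a(n)\geq1+p+\cdots+p^{e-2}\geq1+3(e-2)>e.
        \end{equation*}

        For (b), let $y$ be the element of order $2^{n-1}$ given by Proposition~\ref{prop:two}. Here,
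        $\Oscr[C]=\ZZ[\frac12]\times\ZZ[\frac12]$, so the same proposition shows that $\alpha_C(y)$
        dies in $\K_{2n}(\Oscr[C])$. By Proposition~\ref{prop:upper}, $2^{e(n)}y$ is in the kernel.
        Finally, $n-1>e(n)$ because $2^{n-2}>n$ for $n\geq6$.
    \end{proof}
\end{theorem}

\subsection{The example of the introduction}\label{sec:products}

When $n\equiv1\pmod{p-1}$, the elements of order $p$ found above are ordinary products.

\begin{corollary}\label{cor:products}
    Let $p$ be odd, let $t=1+r(2p-2)$ with $r\geq3$, and let $x\in\K_t(\ZZ)$ be a class that is not
    divisible by $p$. Then, $x\otimes[g]$ is non-zero in $\Hoh_{t+1}(BC;\K(\ZZ))$, but $x\cdot[g]=0$
    in $\K_{t+1}(\ZZ[C])$.
    \begin{proof}
        Take $n=1+r(p-1)$ in the proof of Proposition~\ref{prop:lower}, so that $i=1$ and $a(n)=r$.
        The loop $g$ can be taken as the bottom cell of $M_0\simeq\Sigma\Sph/p$. Hence, $x\otimes[g]$
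        is the image of the reduction of $x$ under
        \begin{equation*}
            \K_t(\ZZ;\ZZ/p)=\K(\ZZ)_{2n}(M_0)\rightarrow\K(\ZZ)_{2n}(B_1).
        \end{equation*}
        This map is injective by~\eqref{eq:symbol}, so $x\otimes[g]$ has order $p$. Since
        $n\geq3p-2$, the kernel of $\alpha_C$ meets the cyclic group $\K(\ZZ)_{2n}(B_1)$
        non-trivially. So, it contains every element of order $p$ in that group.
    \end{proof}
\end{corollary}

Such classes $x$ always exist, as $\K_t(\ZZ)$ has rank one for these $t$. The case $p=r=3$ is the
example of Section~\ref{sec:example}, where $n=7$, $a(7)=3$, and $e(7)=2$.

\subsection{Finite groups}

A class in the homology of $BC$ may die in the homology of a larger group. The transfer limits
how much can be lost.

\begin{lemma}\label{lem:transfer}
    Let $j:C\rightarrow G$ be the inclusion of a subgroup of order $p$ in a finite group, and let
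    $E$ be a spectrum. Suppose that $y\in\Hred_m(BC;E)$ is fixed by $\Aut(C)$ and has order $p^b$.
    Then, $j_*y$ has order at least $p^{b+1}/|G|$.
    \begin{proof}
        Let $\tau:\Sigma^\infty BG_+\rightarrow\Sigma^\infty BC_+$ be the transfer. The double coset
        formula~\cite{feshbach} expresses $\tau\circ Bj$ as a sum over the double cosets $C\gamma C$.
        The term for $\gamma$ is the transfer from $C$ to $C\cap\gamma^{-1}C\gamma$, followed by the
        map to $C$ given by conjugation by $\gamma$.

        If $\gamma$ does not normalize $C$, then the intersection is trivial, and the term has zero
        projection to $\Sigma^\infty BC$. The other $[N_G(C):C]$ terms are induced by automorphisms
        of $C$, which fix $y$. So, the reduced part of $\tau_*j_*y$ is $[N_G(C):C]\,y$. The lemma
        follows because $[N_G(C):C]\leq|G|/p$.
    \end{proof}
\end{lemma}

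\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Choose a subgroup $j:C\rightarrow G$ of order $p$. Write $m=2n$, and set
    \begin{equation*}
        b=\frac{m}{2p-2}-1-e(n).
    \end{equation*}
    Since $p^{e(n)}\leq pn$, the bound in the theorem is at most $p^{b+1}/|G|$. If $b\leq0$, then
    this is at most $1$, and there is nothing to prove.

    Assume that $b>0$. If $p$ is odd, then $p-1$ divides $n$, so $\omega^n$ is trivial and
    $b=a(n)-e(n)$. If $p=2$, then $\Aut(C)$ is trivial, $b=n-1-e(n)$, and $n\geq6$. In both cases,
    Theorem~\ref{thm:cyclic} provides a class $y\in\Hred_m(BC;\K(\ZZ))$ of order $p^b$ that is fixed
    by $\Aut(C)$ and is killed by $\alpha_C$. By naturality, $\alpha_G(j_*y)=0$. By
    Lemma~\ref{lem:transfer}, the order of $j_*y$ is at least $p^{b+1}/|G|$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Infinite groups and other coefficient rings}

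The classes constructed above have such large order that they survive a change of group or of
ring whenever a transfer is available.

\begin{theorem}\label{thm:infinite}
    Let $\Gamma$ be a group containing an element of prime order $p$ that has non-trivial image in
    some finite quotient of $\Gamma$. Let $A$ be a non-zero ring whose additive group is free of
    finite rank. Then, the kernel of $\alpha_{\Gamma,A}$ contains elements of arbitrarily large
    $p$-power order.
    \begin{proof}
        Let $C\rightarrow\Gamma\rightarrow G$ be homomorphisms with $G$ finite and with injective
        composite $j$. Let $y$ be a class of order $p^b$ as in the proof of Theorem~\ref{thm:main},
        and let $y'$ be its image in $\Hoh_m(B\Gamma;\K(A))$. By naturality,
        $\alpha_{\Gamma,A}(y')=0$.

        Restriction of scalars gives a map $\K(A)\rightarrow\K(\ZZ)$ whose composite with
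        $\K(\ZZ)\rightarrow\K(A)$ is multiplication by the rank $d$ of $A$. This map, together with
        $\Gamma\rightarrow G$, sends $y'$ to $d\,j_*y$. By Lemma~\ref{lem:transfer}, $y'$ has order
        at least $p^{b+1}/(d\,|G|)$, and $b$ tends to infinity with $m$.
    \end{proof}
\end{theorem}

The hypothesis on $\Gamma$ holds, for some $p$, whenever $\Gamma$ has torsion and is either
residually finite or virtually torsion-free. Among such groups, those satisfying the
Farrell-Jones conjecture therefore admit a complete answer to Problem~\ref{prob:injective}. Here
is one instance.

\begin{corollary}
    If $\Gamma$ is a subgroup of $\GL_r(\ZZ)$, then $\alpha_\Gamma$ is injective if and only if
    $\Gamma$ is torsion-free.
    \begin{proof}
        The group $\Gamma$ is residually finite, so Theorem~\ref{thm:infinite} applies if it has
        torsion. Bartels, L\"uck, Reich, and R\"uping~\cite{blrr} proved the Farrell-Jones conjecture
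        for $\GL_r(\ZZ)$ and its subgroups. So, $\alpha_\Gamma$ is bijective if $\Gamma$ is
        torsion-free.
    \end{proof}
\end{corollary}

\subsection{Irregular primes}

So far, only the even case of Proposition~\ref{prop:upper} has been used. The odd case gives a
second family of classes in the kernel, which come from the torsion in the even $K$-groups of
$\ZZ$.

\begin{theorem}\label{thm:irregular}
    Let $p$ be an odd prime dividing the numerator of the Bernoulli number $B_{2k}$, where
    $2\leq2k\leq p-3$. Then, $\alpha_{C_p}$ is not injective in degree $4k-1$.
    \begin{proof}
        The odd part of the order of $\K_{4k-2}(\ZZ)$ is the odd part of the numerator of $B_{2k}/4k$
        by~\cite[Theorem VI.10.1]{weibel}. So, there is a class $x\in\K_{4k-2}(\ZZ)$ that is not
        divisible by $p$. As in Corollary~\ref{cor:products}, $x\otimes[g]$ is the image of the
        reduction of $x$ under the map
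        \begin{equation*}
            \K_{4k-2}(\ZZ;\ZZ/p)=\K(\ZZ)_{4k-1}(M_0)\rightarrow\K(\ZZ)_{4k-1}(B_1).
        \end{equation*}
        The spectrum $B_1/M_0$ has no cells below dimension $2p-1$, and $4k<2p-1$. Hence, this map is
        injective, and $x\otimes[g]$ has order $p$.

        Its image $z$ in $\K_{4k-1}(\ZZ[C])$ is killed by $p$ and lies in the $\omega$-eigenspace. The
        component of $z$ in $\K_{4k-1}(\Oscr)$ is zero because $x\otimes[g]$ is reduced. By
        Theorem~\ref{thm:ql}(a), the $p$-primary torsion of $\K_{4k-1}(\Oscr')$ is the torsion
        subgroup of $\Hoh^1(\Oscr',\ZZ_p(2k))$, which is $\Hoh^0(\Oscr',\QQ_p/\ZZ_p(2k))$. The group
        $\Delta$ acts on this by $\omega^{2k}$, and $\omega^{2k}\neq\omega$. So, the component of $z$
        in $\K_{4k-1}(\Oscr')$ is zero as well. By Proposition~\ref{prop:upper}, $z=0$.
    \end{proof}
\end{theorem}

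For instance, $691$ divides the numerator of $B_{12}$, so the assembly map for $C_{691}$ has a
kernel in degree $23$. The least degree in which this paper produces a kernel is $12$, for the
group of order $2$. I do not know whether that is optimal.

\begin{question}
    What is the least $m$ such that $\alpha_G$ fails to be injective in degree $m$ for some group
    $G$?
\end{question}

\end{document}
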